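# Edit-Preserving Isomorphism and Stationary Coding of Markov Sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isomorphism between two random processes is *edit-preserving* if changing finitely many letters of either process changes only finitely many letters of the other. Krieger's ratio group is an obstruction to such codes. We show that for mixing Markov sources of equal entropy rate it is the only one. More generally, any two such sources admit an isomorphism that keeps finite every edit whose likelihood ratio lies in both ratio groups. It follows that noiseless coding into equiprobable letters is possible with zero redundancy and finite error propagation. It also follows that any two IID sources of equal entropy are isomorphic by a code that carries finite rearrangements to finite rearrangements.

## I. Introduction

Noiseless stationary coding seeks an invertible, time-invariant map from one random process to another. By the theorems of Ornstein [1] and Friedman and Ornstein [2], such a map exists between two mixing Markov sources exactly when their entropy rates agree. These theorems do not say how the code responds to a local change. If one source letter is corrected, must infinitely many code letters be rewritten? If one code letter is corrupted, are infinitely many source letters lost?

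For block codes with positive redundancy, questions of this kind are studied under the names smoothness and update efficiency [3], [4]. For stationary codes they concern the *homoclinic relation*, which joins two sequences when they differ in finitely many places. An isomorphism can destroy this relation completely: Ornstein and Weiss [5] recoded sources so that every finite segment is determined by the letters outside it.

The closest earlier work concerns finitary codes, which Keane and Smorodinsky [6] constructed between mixing Markov sources of equal entropy rate. Krieger [7] showed that finite expected coding time in both directions forces a code to preserve the homoclinic relation, and hence a group $\Delta$ of probability ratios. Finite expected coding time is very restrictive, however. It also preserves the information variance [8], a distinguished coset of $\Delta$ [9], and the $\beta$-function [10]. For IID sources it is possible only when the two distributions are permutations of each other [10]. Schmidt [11] studied isomorphisms that preserve the stable and unstable relations separately.

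This leaves the question of which sources admit a code that preserves the homoclinic relation. To our knowledge it has not been answered even for IID sources. We prove the converse to Krieger's obstruction: **entropy rate and $\Delta$ are complete invariants.** None of the finer invariants survives. We do not claim that our codes are finitary, or that the number of altered letters has finite mean.

The proof borrows markers and reserved letters from [6], the matching of names from [1], and the use of joinings from Burton and Rothstein [12]. Its main step cuts the words of both sources into copies of one weighted set, in such a way that a typical edit stays inside its copy. Marton's transportation inequality then lets us match these copies without disturbing the code already built at shorter lengths.

Section II collects definitions and tools. Section III states the necessary condition and the main theorem, Section IV constructs the code, and Section V gives examples. A synchronization lemma is proved in the Appendix.

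## II. Preliminaries

### A. Sources and notation

A *source* is a stationary, irreducible, aperiodic Markov chain on a finite alphabet with at least two letters. Throughout, $X$ and $Y$ are sources with process distributions $\mu,\nu$ and a common entropy rate $h$ in nats. All words and sequences use only transitions of positive probability. We write $\mu_n$ for the distribution of $n$ consecutive letters and $\mu(u)$ for the probability of a word $u$. Definitions made for $X$ apply equally to $Y$.

We use three standard facts.

- The largest probability of a word decays exponentially in its length.
- Under $\mu_n$, $-\ln\mu(u)=nh+O_P(\sqrt n)$.
- There is a function $\psi(b)\to0$ such that conditioning on letters at distance greater than $b$ from an interval multiplies the probability of each word on that interval by a factor in $[1-\psi(b),1+\psi(b)]$.

### B. Stationary codes

A *stationary code* is a measurable map of two-sided sequences that commutes with the shift. An *isomorphism* is a stationary code that carries $\mu$ to $\nu$ and is invertible outside null sets. A *joining* is a stationary coupling of $\mu$ and $\nu$. The set of joinings is weakly compact.

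### C. Edits, ratio groups, and charges

Write $x\sim x'$, and call the passage from $x$ to $x'$ an *edit*, if the two sequences differ in finitely many places. If $P$ is the transition matrix, the *likelihood ratio* of the edit is
$$
J(x,x')=\prod_i \frac{P(x'_i,x'_{i+1})}{P(x_i,x_{i+1})}.
$$
Edits can be reversed and placed side by side, so the values of $J$ form a group. This is the *ratio group* $\Delta_X$. For an IID source it is generated by the ratios of the letter probabilities.

An *elementary edit* $\tau$ replaces a specified word starting at time $0$ by another word with the same length, first letter, and last letter. It is injective where it applies, and it multiplies $\mu$ by a constant $J(\tau)$. Up to a shift, every edit is one of these countably many maps. Hence every set of probability one contains a set of probability one that is closed under shifts and edits.

To keep track of more than likelihood ratios, we fix a *charge system*. It consists of a torsion-free abelian group $G$, a homomorphism $w:G\to(\mathbb R_{>0},\times)$, and a charge $c(e)\in G$ for each transition $e$ of either source, such that $w(c(e))$ is the transition probability. We may assume that the charges generate $G$.

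The charge $c(u)$ of a word is the sum of the charges of its transitions. Thus
$$
\mu(u)=\mu(u_1)\,w(c(u)). \tag{1}
$$
For $x\sim x'$, let $c(x,x')$ be the net charge gained in the edit, so that $w(c(x,x'))=J(x,x')$. These net charges form a subgroup $G_X$. Put
$$
\Gamma=G_X\cap G_Y .
$$
This group is free abelian of finite rank, possibly zero.

### D. Couplings

We use Marton's inequality [13], in the form for mixing Markov chains that follows from [14, Theorem 1]. There is a constant $C_0$, depending only on the source, such that any distribution $\rho$ on words of length $n$ can be coupled with $\mu_n$ so that
$$
E[\text{number of differing letters}]\le C_0\sqrt{n\,D(\rho\|\mu_n)}. \tag{2}
$$
We also use Birkhoff's theorem: a coupling of the uniform distributions on two finite sets of equal size is a mixture of bijections.

The next lemma is a familiar smoothing argument for random walks.

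**Lemma 1.** *Let $t$ be the $\ell$ source letters following a given letter $a$, and let $\gamma\in G_X$. The total variation distance between the distributions of $(t_\ell,c(at))$ and $(t_\ell,c(at)+\gamma)$ tends to zero as $\ell\to\infty$.*

*Proof.* Assume $\gamma\ne0$, and write $\gamma=c(u')-c(u)$ with $u,u'$ of the same length and with the same end letters. Cut $t$ into pieces of that length. Condition on which pieces lie in $\{u,u'\}$ and on all the other letters. This fixes $t_\ell$. The charge is then a constant plus $\gamma$ times a binomial variable whose success probability is fixed in $(0,1)$. The number of trials tends to infinity in probability, so the binomial distribution is asymptotically invariant under a unit shift. $\square$

### E. Parsers

A *parser* of length $N$ is a shift-equivariant rule that selects disjoint intervals of length $N$, called *slots*, in each sequence. Whether an interval is a slot must depend only on a bounded window containing it. In a finite word we count only those slots whose windows lie inside the word.

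The following lemma, proved in the Appendix, gives parsers that ignore local changes and can be synchronized across the two sources.

**Lemma 2.** *Each source has a word $\omega$ for which the following holds. Let $\eta>0$, let $N$ be sufficiently large, let $\theta$ be a coupling of $\mu_N$ and $\nu_N$, and let $\mathcal R$ be a set of pairs of words of length $N$. Then the two sources have parsers of length $N$ with these properties.*

*(a) If an interval of length $N$ contains two occurrences of $\omega$, then changing letters between them does not change the slots.*

*(b) The probability that $[0,N)$ is a slot with content $z$ is at most $2\mu(z)/N$, and likewise for $\nu$.*

*(c) For all large $n$, there is a coupling of $\mu_n$ and $\nu_n$ under which the expected number of intervals that are slots in both words, with contents in $\mathcal R$, is at least $(\theta(\mathcal R)-\eta)n/N$.*

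## III. Necessary and Sufficient Conditions for Edit-Preserving Codes

The necessary condition is Krieger's argument [7].

**Lemma 3.** *Let $\phi$ be an isomorphism from $X$ to $Y$. For almost every $x$, if $x\sim x'$ and $\phi x\sim\phi x'$, then $J(x,x')=J(\phi x,\phi x')$.*

*Proof.* Let $\tau,\tau'$ be shifted elementary edits of the two sources, and let $E$ be the set where $\phi\tau x=\tau'\phi x$. Then
$$
J(\tau)\mu(E)=\mu(\tau E)=\nu(\tau'\phi E)=J(\tau')\mu(E).
$$
So $E$ is null unless the two ratios agree. There are only countably many pairs $\tau,\tau'$. $\square$

**Theorem 1.** *Let $X$ and $Y$ have equal entropy rates, and fix any charge system. There are an isomorphism $\phi$ and a set $\Omega$ of probability one, closed under shifts and edits, such that for all $x,x'\in\Omega$ and $\gamma\in\Gamma$,*
$$
x\sim x'\ \text{ and }\ c(x,x')=\gamma
\quad\Longleftrightarrow\quad
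\phi x\sim\phi x'\ \text{ and }\ c(\phi x,\phi x')=\gamma .
$$

**Corollary 1.** *Sources of equal entropy rate admit an isomorphism under which, almost surely, an edit of either source changes finitely many letters of the other exactly when its likelihood ratio lies in $\Delta_X\cap\Delta_Y$. In particular, two sources admit an edit-preserving isomorphism if and only if they have the same entropy rate and the same ratio group.*

*Proof.* Let the charge of a transition be the logarithm of its probability, with $w=\exp$. Apply Theorem 1 and Lemma 3. Equality of entropy rates is necessary for any isomorphism. $\square$

**Corollary 2.** *Any two IID sources of equal entropy admit an isomorphism $\phi$ such that, on a set of probability one, $x'$ is a finite rearrangement of $x$ if and only if $\phi x'$ is a finite rearrangement of $\phi x$.*

*Proof.* Let $G$ be the free abelian group on the disjoint union of the two alphabets. Charge each transition with its second letter. The edits of zero charge are exactly the finite rearrangements. $\square$

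## IV. A Construction of Edit-Preserving Codes

### A. Stages

A *stage* consists of a length $N$, a finite set $S$ with a map $c:S\to\Gamma$, and, for each source, a parser of length $N$ and a collection of disjoint *cells*. A cell is a set of distinct words $\{z[s]:s\in S\}$ of length $N$. Its words share their first and last letters, and $c(z[s])-c(s)$ does not depend on $s$. Each cell has a *color*, taken from a set common to the two sources.

A slot whose content is a word $z[s]$ of some cell is a *block*, and $s$ is its *core*. A *change of core* replaces $z[s]$ by another word of the same cell. We require that a change of core never alter the slots.

By this requirement and (1), the core of a block, given the block's position and cell, has distribution
$$
\sigma(s)=\frac{w(c(s))}{\sum_{s'}w(c(s'))}. \tag{3}
$$
For the same reason, the cores in a finite word are IID with distribution $\sigma$, given the positions and cells of the blocks and the letters outside them. The distribution $\sigma$ is the same for both sources.

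A block of $x$ and a block of $y$ are *common* if they have the same interval and color. They are *matched* if they also have the same core. The stage has *accuracy* $\epsilon$ if, for all large $n$, some coupling of $\mu_n$ and $\nu_n$ has at least $(1-\epsilon)n/N$ common blocks in expectation.

The trivial stage has $N=1$, every position a slot, every letter a cell, and a single color. It has accuracy $\epsilon$ for every $\epsilon>0$.

### B. Refining a stage

**Lemma 4.** *Let $\mathcal S$ be a stage of accuracy $\epsilon\in(0,1/10]$. Let $\epsilon'>0$, and let $\mathcal T$ be a finite set of elementary edits of the two sources with charges in $\Gamma$. There is a stage $\mathcal S'$ of accuracy $\epsilon'$ with the following properties.*

1. *Its blocks have a main segment, at a fixed place at least $1/\epsilon'$ letters from either end. For a block of color $\kappa$ and core $s'$, this segment is a word $\alpha(\kappa,s')$ in $X$ and a word $\beta(\kappa,s')$ in $Y$.*
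2. *The color and core determine certain subintervals of the main segment, called paired intervals. In matched $\mathcal S'$-blocks, each paired interval carries matched $\mathcal S$-blocks. Giving those two $\mathcal S$-blocks a common new core is a change of core of the $\mathcal S'$-blocks that leaves them matched.*
3. *With $\mu$-probability at most $7\epsilon$, time $0$ lies in an $\mathcal S'$-block but in none of its paired intervals.*
4. *For each $\tau\in\mathcal T$, with probability at most $\epsilon'$ the edit $\tau$ applies but is not a change of core of an $\mathcal S'$-block containing time $0$.*

*Proof.* Let $N,S,\sigma$ belong to $\mathcal S$. We choose a small $\eta$, then a large integer $K$, and then let $n\to\infty$. Put $\ell=\lfloor n^{0.9}\rfloor$ and $N'=n+4\ell$. Write a word of length $N'$ as
$$
z=g\,x\,t\,r\,g',
$$
where the main segment $x$ has length $n$ and the other four parts have length $\ell$. We call $g,g'$ the *guards* and $r$ the *reserve*. Steps 1 to 3 are carried out for each source.

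*Step 1: Removing the old cores.* Let $m=\lfloor(1-2\epsilon)n/N\rfloor$. By the accuracy of $\mathcal S$ and the ergodic theorem, $x$ has at least $m$ blocks with probability $1-o(1)$. Discard the other words.

Fix $s_0\in S$. Let $\bar x$ be obtained from $x$ by resetting the cores $s_1,\dots,s_m$ of its first $m$ blocks to $s_0$. Call $v=\bar xt$ the *body*. The removed cores are IID with distribution $\sigma$ and independent of the body. The probability of a given body is
$$
\mu(v)\,\sigma(s_0)^{-m}=\frac{\mu(xt)}{\prod_{i\le m}\sigma(s_i)} .
$$
The left side shows that this probability depends only on the first letter and charge of $v$. The right side shows that its negative logarithm is $I+O_P(\sqrt n)$, where
$$
I=(n+\ell)h-mH(\sigma).
$$
The number $I$ is the same for both sources. This is where equality of the entropy rates is used.

*Step 2: Grouping bodies by charge.* An edit from $\mathcal T$, applied anywhere inside $x$, creates, removes, or alters a bounded number of blocks. It therefore changes the multiset of the first $m$ cores in a bounded number of entries. Since
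$$
c(v)=c(xt)-\sum_{i\le m}\bigl(c(s_i)-c(s_0)\bigr),
$$
the edit changes $c(v)$ by an element of a finite set $\Gamma_0\subset\Gamma$ that does not depend on $n$, provided both bodies are defined.

In a fixed basis of $\Gamma$, let $F=\{0,\dots,K-1\}^{\operatorname{rank}\Gamma}$. Tile every coset of $\Gamma$ in $G$ periodically by translates of $F$, called *boxes*. Shift the tiling by a uniformly chosen element of $F$. The probability that $c(v)+\Gamma_0$ leaves the box of $c(v)$ is then $O(1/K)$. Fix $K$, and for each $n$ a shift, so that this probability is at most $\eta$.

A *family* $f$ specifies a first letter, a last letter, and a box $b+F$. For $\gamma\in F$, let $V_{f,\gamma}$ be the set of bodies with these end letters and charge $b+\gamma$. Let $p_{f,\gamma}$ be its probability, and put $p_f=\min_\gamma p_{f,\gamma}$. Each body in $V_{f,\gamma}$ has probability $\rho_f w(\gamma)$, for a number $\rho_f$ depending only on $f$.

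Charges are determined by transition counts, so at most $n^d$ families occur, for a constant $d$. Retain the families that satisfy
$$
\max_\gamma p_{f,\gamma}\le(1+\eta)p_f,\qquad
p_f\ge n^{-d-1},\qquad
|\ln\rho_f+I|\le n^{0.6}. \tag{4}
$$
These have total probability $1-o(1)$. Indeed, Lemma 1, applied to $t$ given $\bar x$, yields
$$
\sum_f\bigl(\max_\gamma p_{f,\gamma}-p_f\bigr)\to0,
$$
which handles the first condition. The second follows by counting families, and the third follows from Step 1.

*Step 3: Forming cells of one shape.* Define
$$
T=e^{I+n^{0.7}},\qquad
T_\gamma=\lfloor T/w(\gamma)\rfloor,\qquad
M_f=\lceil T\rho_f/p_f\rceil .
$$
By (4), $T$ and $M_f$ tend to infinity uniformly, and $M_f\le e^{2n^{0.7}}$. Since $|V_{f,\gamma}|=p_{f,\gamma}/(\rho_fw(\gamma))$,
$$
T_\gamma\le |V_{f,\gamma}|\,M_f\le(1+\eta+o(1))\,T_\gamma. \tag{5}
$$
Choose a set $W_{f,\gamma}\subset V_{f,\gamma}\times\{1,\dots,M_f\}$ with exactly $T_\gamma$ elements.

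Classify reserve words by their end letters and charge. For each $f$, cut every class into pieces of size $M_f$, and number the words within each piece. The words left over have total probability $o(1)$. There are at most $n^{O(1)}e^{2n^{0.7}}$ of them, and each has probability exponentially small in $\ell$.

A new cell is specified by a retained family $f$, one of its reserve pieces, and guards $g,g'$ that both contain $\omega$, subject to the joining transitions being allowed. The cell consists of the words with those guards, with reserve in that piece, and with
$$
(\text{body},\ \text{number of the reserve word})\in\bigcup_{\gamma\in F}W_{f,\gamma}.
$$
The cores $s_1,\dots,s_m$ are unrestricted. The cells are disjoint.

If $f$, $\gamma$, the guards, the piece, and the old cores are fixed, all elements of $V_{f,\gamma}\times\{1,\dots,M_f\}$ give equiprobable words. Also, each guard contains $\omega$ with probability $1-o(1)$. By (5), the cells therefore have total probability at least $1-2\eta$.

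Within a cell, the charge of a word is a constant plus $\gamma+\sum_i c(s_i)$. Every cell of either source can thus be indexed by
$$
S'=\{(\gamma,j,s_1,\dots,s_m):\ \gamma\in F,\ 1\le j\le T_\gamma,\ s_i\in S\},
$$
with charge $\gamma+\sum_i c(s_i)\in\Gamma$. The indexing is chosen in Step 5.

*Step 4: Colors and parsers.* A color is a pair $(f,f')$ of retained families, one from each source. Let $a_f$ be the share of $f$ in the total probability of the $X$-cells, and define $a_{f'}$ likewise for $Y$.

Distribute the cells of $f$ among the colors $(f,f')$ in the proportions $a_{f'}$. Distribute those of $f'$ in the proportions $a_f$. Each cell has fixed guards, so its probability is exponentially small in $\ell$. There are only polynomially many colors, so the total rounding error is $o(1)$.

Hence some coupling $\theta$ of $\mu_{N'}$ and $\nu_{N'}$ puts both words in cells of the same color with probability at least $1-3\eta$. Apply Lemma 2, with $\mathcal R$ the set of such pairs. By (a), changes of core do not alter slots. By (c), the new stage has accuracy $4\eta$.

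*Step 5: Aligning with the old stage.* Fix a color $(f,f')$ and $\gamma\in F$. Draw a uniform element of $W_{f,\gamma}$, and fill in its $m$ old cores independently from $\sigma$. By (4) and (5), the resulting main segment has density at most $2n^{d+1}$ with respect to $\mu_n$. By (2), it can be coupled with a $\mu_n$-word so that they differ in $O(\sqrt{n\ln n})$ places on average. The same holds for $W_{f',\gamma}$ and $\nu_n$.

Compose these two couplings with the coupling that witnesses the accuracy of $\mathcal S$. Changing one letter affects a bounded number of old blocks. The two main segments therefore have at least $(1-\epsilon)n/N-o(n)$ common old blocks in expectation.

Call the interval of a common block *paired* if that block is among the first $m$ in both words. Each word has at most $2\epsilon n/N+1$ further blocks. For large $n$, uniformly in $f,f',\gamma$, it follows that
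$$
E[\text{number of paired intervals}]\ge(1-6\epsilon)n/N. \tag{6}
$$

The paired intervals depend only on the two bodies. We have coupled the uniform distributions on $W_{f,\gamma}$ and $W_{f',\gamma}$, and both sets have $T_\gamma$ elements. By Birkhoff's theorem, some bijection between them satisfies (6) on average. For this color, give corresponding elements the same number $j$.

For each $j$, choose a bijection from the first $m$ blocks of the $X$-body to those of the $Y$-body that fixes every paired interval. The core $(\gamma,j,s_1,\dots,s_m)$ now designates element $j$ on each side, with $s_i$ placed in the $i$th $X$-block and in its image. This indexes every cell of the color, and it proves properties 1 and 2.

By (3) for the new stage, $j$ is uniform given a block's position, its cell, and $\gamma$. By (6), the expected number of positions of a new block that lie outside paired intervals is at most $4\ell+6\epsilon n\le7\epsilon N'$. Blocks start with frequency at most $1/N'$, so stationarity gives property 3.

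*Step 6: Edits.* Draw $z$ from $\mu_{N'}$. Suppose that $\tau\in\mathcal T$ applies at a given place inside the main segment and produces $z'$. If both words lie in cells and their body charges lie in the same box, then they have the same family, guards, and reserve. They therefore lie in the same cell.

The probability that $z$ lies in no cell is at most $2\eta$. The probability that $\tau$ applies and $z'$ lies in no cell is at most $2\eta/J(\tau)$. The probability of leaving the box is at most $\eta$. Only an $o(1)$ fraction of places fail to put the whole edit inside the main segment.

Time $0$ is outside all slots with probability at most $4\eta$. By Lemma 2(b), the probability in property 4 is therefore at most
$$
4\eta+2\bigl(3\eta+2\eta/J(\tau)+o(1)\bigr).
$$
The same argument applies to edits of $Y$. Taking $\eta$ small and $n$ large completes the proof. $\square$

### C. Proof of Theorem 1

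List all elementary edits of either source with charge in $\Gamma$. Put $\epsilon_k=2^{-k}/10$. Starting from the trivial stage, use Lemma 4 to construct stages $\mathcal S_k$ of accuracy $\epsilon_k$, with property 4 holding at stage $k$ for the first $k$ edits in the list.

Let $E_k$ be the event that time $0$ lies in matched $\mathcal S_k$-blocks of $(x,y)$. Let $E_k'$ be the event that it lies in a paired interval of matched $\mathcal S_{k+1}$-blocks. Both events depend on finitely many letters, and $E_k'\subset E_k\cap E_{k+1}$. Property 3 concerns only the marginal $\mu$, so *every* joining $\lambda$ satisfies
$$
\lambda(E_{k+1}\setminus E_k')\le7\epsilon_k. \tag{7}
$$

Take a coupling that witnesses the accuracy of $\mathcal S_k$. Redraw all cores from that stage's distribution (3), using a single draw for each pair of common blocks. This preserves both marginals. Averaging over shifts and taking a weak limit as $n\to\infty$ gives a joining $\lambda_k$ with $\lambda_k(E_k)\ge1-\epsilon_k$.

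Let $\lambda$ be a weak limit point of the $\lambda_k$. Summing (7) gives $\lambda(E_k)\ge1-14\epsilon_k$, and then $\lambda(E_k')\ge1-14\epsilon_k$. By the Borel–Cantelli lemma, almost surely every shift of $(x,y)$ lies in $E_k'$ for all large $k$.

Define a sliding-block code $\phi_k$ by writing $\beta(\kappa,s)$ on the main segment of each $\mathcal S_k$-block of $x$, and a fixed letter elsewhere. Define $\chi_k$ on $y$ in the same way, using $\alpha$. Then, $\lambda$-almost surely and coordinatewise,
$$
y=\lim_k\phi_k(x),\qquad x=\lim_k\chi_k(y).
$$
Thus $\phi=\lim\phi_k$ is an isomorphism with inverse $\chi=\lim\chi_k$.

Now let $\tau$ be an elementary edit of $X$ with charge $\gamma\in\Gamma$. By property 4, almost surely on the set where $\tau$ applies, there is a $k$ such that:

- $\tau$ is a change of core of the $\mathcal S_k$-block containing $0$;
- $(x,y)\in E_j'$ for all $j\ge k$.

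Put $x'=\tau x$, and make the same change of core in $y$ to obtain $y'$. Then $y\sim y'$ and $c(y,y')=\gamma$. By property 2 and induction, for every $j\ge k$ the $\mathcal S_j$-blocks containing $0$ keep their interval and remain matched in $(x',y')$.

Fix a time $i$. For large $j$ it lies in the main segment of an $\mathcal S_j$-block of $x$. By property 1, that block also contains $0$ once $1/\epsilon_j>|i|$. Hence $\phi_j(x')_i=y'_i$ for all large $j$, and so $\phi(x')=y'$.

The same argument applies to $\chi$ and the edits of $Y$. Intersect the countably many sets of probability one obtained in this way with the set where $\chi\phi$ is the identity. Then pass to a subset of probability one that is closed under shifts and edits. This subset is the required $\Omega$. $\square$

## V. Examples

*Coding into equiprobable letters.* Let $X$ have entropy rate $\ln k$, and let $Y$ be IID and equiprobable on $k$ letters. Then $\Delta_Y=\{1\}$. Corollary 1 gives a zero-redundancy, zero-error stationary code in which finitely many corrupted code letters almost surely cause only finitely many decoding errors. In the other direction, every source edit of likelihood ratio one needs only a finite update. By Lemma 3, no isomorphism can give finite updates for other source edits.

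*Meshalkin's sources* [16]. The distributions $p=(\frac14,\frac14,\frac14,\frac14)$ and $q=(\frac12,\frac18,\frac18,\frac18,\frac18)$ both have entropy two bits. Their ratio groups are $\{1\}$ and $4^{\mathbb Z}$, so no isomorphism between them preserves all edits. By Corollary 2, some isomorphism nevertheless preserves finite rearrangements in both directions.

*Failure of the finer invariants.* Consider the IID sources with letter distributions $q\times p$ and $q\times q$.

| Source | Entropy (bits) | Ratio group | Coset of letter probabilities | Information variance (bits²) |
|---|---|---|---|---|
| $q\times p$ | 4 | $4^{\mathbb Z}$ | $2\cdot4^{\mathbb Z}$ | 1 |
| $q\times q$ | 4 | $4^{\mathbb Z}$ | $4^{\mathbb Z}$ | 2 |

Either of the last two columns rules out an isomorphism with finite expected coding time in both directions [8], [9]. Corollary 1 gives an edit-preserving isomorphism.

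## Appendix: Proof of Lemma 2

*Markers.* Choose a letter $a$ and distinct words $u,v$ of a common length $k$, each of which begins with $a$ and can be followed by $a$. Consider the $2^j$ words
$$
u^6\,vu\,\zeta\,a,\qquad \zeta\in\{uv,vu\}^j. \tag{8}
$$
They have a common probability $C_1\vartheta^j$, where $0<\vartheta\le1/4$. Given a small $\pi>0$, take the largest $j$ with $C_1(2\vartheta)^j\ge\pi$. Each word then has probability $o(\pi)$, so some subset has total probability $\pi(1+o(1))$. Call its members *markers*. Their length is $M=\Theta(\ln(1/\pi))$. We use the same $\pi$ for both sources, and take it so small that $M>N$.

No three consecutive pieces of length $k$ in $vu\zeta$ are equal. Hence $vu\zeta a$ has no subword of length $5k$ with period $k$, and no marker contains $\omega=u^{11}$.

Two markers overlap in fewer than $6k$ letters. To see this, suppose that the second starts $d>0$ letters after the first, and that its prefix $u^6$ lies inside the first. If $d\ge5k$, this produces the periodic subword just excluded. If $d<5k$, the two prefixes overlap in more than $k$ letters, so they belong to the same maximal run of period $k$. That run ends at a fixed distance from the start of each marker, which forces $d=0$.

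By this overlap bound and the Markov property, markers occur at two given distinct places with probability $O(\pi^2)$.

*The parser.* Put $b=\lceil\sqrt N\rceil$ and $\Lambda=N+b$, and let $C$ be a large constant. The *age* of time $i$ is its distance from the latest time $i'\le i$ at which a marker ends. Declare $(i-N,i]$ a slot if the age of $i$ is a positive multiple of $\Lambda$ and is at most $C/\pi$. Slots are separated by at least $b$ letters.

A marker that meets the letters between the two copies of $\omega$ in (a) would have to contain one of those copies, since $M>N$. This is impossible both before and after the change, which proves (a).

If $(i-N,i]$ is a slot, then the age of $i-\Lambda$ is a multiple of $\Lambda$. The probability of each age is nonincreasing in the age, so this event has probability at most $1/\Lambda+2\pi$. It depends only on letters up to time $i-\Lambda$. The probability in (b) is therefore at most $(1+\psi(b))(1/\Lambda+2\pi)\mu(z)$. This proves (b) for large $N$ and small $\pi$.

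*Coupling the markers.* Consider a window of $L=\lceil C^2/\pi\rceil$ letters. Its *pattern* is the set of endpoints of the markers contained in it.

We use the process form of the Chen–Stein bound [15, Theorems 2 and 3]. For indicators $I_i$ with neighborhoods $B_i\ni i$, the total variation distance to independent indicators with the same means is at most a universal constant times
$$
\sum_i\sum_{j\in B_i}EI_i\,EI_j
+\sum_i\sum_{j\in B_i\setminus\{i\}}E[I_iI_j]
+\sum_iE\bigl|E[I_i\mid I_j,\ j\notin B_i]-EI_i\bigr|.
$$
With neighborhoods of radius $2M$, this is $O(LM\pi^2+L\pi\psi(M))$, which tends to zero with $\pi$. The two sources have marker rates $\pi(1+o(1))$, so their patterns can be coupled to agree with probability $1-o(1)$.

A pattern prescribes the slots that follow its markers and end within the window. A time lies within $\Lambda$ steps before the end of such a slot if its age, computed from the pattern, is at most $C/\pi-\Lambda$, and neither a marker endpoint nor the end of the window comes in the next $\Lambda$ steps. The expected number of prescribed slots is therefore at least
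$$
\bigl(1-C^{-1}-e^{-C}-o(1)\bigr)L/\Lambda. \tag{9}
$$

*Coupling the contents.* Fix a common pattern $\mathcal P$. First couple the *unconditioned* distributions $\mu_L$ and $\nu_L$ from left to right. Given the letters through one prescribed interval, the content of the next has distribution within $\psi(b)$ of the stationary one in each source. We can thus make each pair of contents belong to $\mathcal R$ with probability at least $\theta(\mathcal R)-2\psi(b)$.

Next use (2) to replace each word by one drawn conditionally on having pattern $\mathcal P$. The divergence involved is $\ln(1/\Pr(\mathcal P))$. Write $h_2$ for the binary entropy function. After averaging over patterns, the expected number of altered letters in each word is at most
$$
C_0\sqrt{L\,H(\text{pattern})}\le C_0L\sqrt{h_2(2\pi)}=o(L/N),
$$
where $\pi\to0$ with $N$ fixed. Each altered letter spoils at most one slot. When the patterns disagree, couple the conditional distributions arbitrarily. This gives a coupling of $\mu_L$ and $\nu_L$.

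Finally, repeat this coupling in successive windows separated by gaps of length $b$. Conditioning on the earlier windows costs at most $2\psi(b)$ in total variation per window. For large $n$, (9) shows that the expected count in (c), divided by $n/N$, is at least
$$
\theta(\mathcal R)-C^{-1}-e^{-C}-b/\Lambda-4\psi(b)-o(1).
$$
Choosing $C$ large, then $N$ large, and then $\pi$ small proves (c). $\square$
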